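\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rk}[thm]{Remark}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ba}{\mathbf a}
\newcommand{\sO}{\mathscr O}
\newcommand{\bA}{\mathbb A}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title[Log canonical thresholds in mixed characteristic]
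{On finite determinacy and gaps for log canonical thresholds in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $\fm$-adic semicontinuity theorem for log canonical thresholds on
excellent regular local rings of mixed characteristic with perfect residue
field, in every dimension and for every prime. We deduce Koll\'ar's gap
conjecture for such rings in each dimension, outside a finite set of residue
characteristics. The method is to approximate the space of arcs by
finite-dimensional spaces of jets, and to add two valuations by letting their
jets collide.
\end{abstract}
\maketitle

\section*{Introduction}

The log canonical threshold $\lct(\fa)$ of an ideal $\fa$ in a regular local ring
$(R,\fm)$ is an infimum over infinitely many divisors. This paper is about the
extent to which it can be read off from a single truncation $R/\fm^N$ when $R$
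has mixed characteristic.

Over a field of characteristic zero the answer is the \emph{$\fm$-adic
semicontinuity theorem} of Koll\'ar \cite{Ko2} and of de Fernex, Ein, and
Musta\c t\u a \cite[1.4]{dFEM}: if a divisor $E$ computes the threshold of $\fa$,
then terms of higher order along $E$ have no effect on the threshold. Combined
with the limit construction of \cite{dFM}, it gives Shokurov's ascending chain
condition on smooth varieties \cite{dFEM}, which was later proved for singular
varieties in \cite{HMX}. In particular it gives Koll\'ar's \emph{gap
conjecture} \cite[8.16]{Ko1}, \cite{Ko2}, that in each dimension some interval
$(1-\epsilon,1)$ contains no thresholds.

Koll\'ar's proof of semicontinuity uses the minimal model program. The proof in
\cite{dFEM} uses log resolutions and the connectedness theorem, and thereby
Kawamata--Viehweg vanishing. In mixed characteristic the minimal model program
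is available for threefolds with residue characteristics greater than $5$
\cite{BMP}, but in general dimension one has none of these tools. There are
results on related invariants, such as Sato's chain condition for $F$-pure
thresholds \cite{Sa} and the theory of perfectoid pure thresholds \cite{CFM}. For
the log canonical threshold itself we know of no earlier form of either the
semicontinuity theorem or the gap theorem in mixed characteristic and arbitrary
dimension.

We turn to the results. Call a ring \emph{admissible} if it is an excellent
regular local ring of positive dimension whose residue field is perfect of
characteristic $p>0$. The local ring at a closed point of a regular scheme flat
and of finite type over $\ZZ$ is an example. No condition is put on the
ramification of $p$, and we allow $p=0$ in the ring, so that the two
characteristics can be compared. Our first theorem holds for every $p$.

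\begin{thm*}[\ref{st:semicont}]
Let $R$ be admissible, and let $E$ be a divisor over $R$ that computes
$\lct(\fa)$. Put $\fq=\{f\in R\mid \ord_E f>\ord_E\fa\}$. If
$\fb+\fq=\fa+\fq$, then $\lct(\fb)=\lct(\fa)$.
\end{thm*}

There is a companion statement that does not presuppose a divisor computing the
threshold, and in which the ring may change along with the ideal.

\begin{thm*}[\ref{st:pause}, \ref{st:determinacy}]
Let $R$ be admissible, and suppose that $\lct(\fa+\fm^N)=\lct(\fa+\fm^{N+1})$.
Then this number is $\lct(\fa)$. It is also $\lct(\fa')$ whenever $R'$ is
admissible and some isomorphism $R/\fm^{N+1}\cong R'/\fm'^{N+1}$ carries the
image of $\fa$ to the image of $\fa'$.
\end{thm*}

In \S\ref{s:gaps} we apply this to the set of all thresholds. The case $c=1$ of
the next theorem is the gap conjecture in large residue characteristic.

\begin{thm*}[\ref{st:gap}]
For every $n\geq1$ and real $c>0$ there are $\epsilon>0$ and $p_0$ such that no
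ideal in an admissible ring of dimension $n$ and residue characteristic $p>p_0$
has its log canonical threshold in $(c-\epsilon,c)$.
\end{thm*}

The bound $p_0$ depends only on $n$ and $c$. The rings and ideals in question do
not form a bounded family, so the theorem does not follow from the case of
characteristic zero by reduction modulo $p$. We also prove a version with
exponents in a set satisfying the descending chain condition \eqref{st:dcc}, and
we describe the limits of thresholds as $p\to\infty$ \eqref{st:limits}. It
follows that a strictly increasing sequence of thresholds in a fixed dimension
involves only finitely many residue characteristics. We do \emph{not} prove the
ascending chain condition for a fixed prime; see \eqref{rk:fixed_p}.

In \S\ref{s:add} we prove the following substitute for the connectedness
theorem. Here $A$ denotes log discrepancy.

\begin{thm*}[\ref{st:add}]
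Let $R$ be admissible, let $v$ and $w$ be divisorial valuations centered at
$\fm$, and let $\fb_1,\dotsc,\fb_r$ be nonzero proper ideals. There is a
divisorial valuation $u$ centered at $\fm$ with
\[
 A(u)\leq A(v)+A(w)\qquad\text{and}\qquad
 u(\fb_j)\geq v(\fb_j)+w(\fb_j)\quad\text{for all $j$.}
\]
\end{thm*}

In characteristic zero, a closely related inequality for filtrations was proved
by Xu and Zhuang \cite{XZ} by means of multiplier ideals. We place a jet for $v$
and a jet for $w$ at two points of a curve and let the points come together.
Over a field this degeneration is the factorization structure on jet spaces
\cite{BD,KV}. In mixed characteristic the curve has to vary with the jets.

For this we need to express log discrepancies through dimensions of spaces of
jets, which is done in \S\ref{s:jets}. Over a field the formula
\eqref{st:contact} is due to Musta\c t\u a \cite{Mu} and to Ein, Lazarsfeld, and
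Musta\c t\u a \cite{ELM}, and in positive characteristic to Zhu \cite{Zh}, whose
induction on blowups we follow. Our coordinates on jets are Teichm\"uller digits,
as in the work of Greenberg \cite{Gr} and Borger \cite{Bo}. The comparison of
rings through their truncations is modeled on Deligne's theory of close local
fields \cite{De}.

\subsection*{Notation and conventions}
Throughout, $(R,\fm,k)$ is an excellent regular local ring of dimension
$n\geq1$, and $x_1,\dotsc,x_n$ is a regular system of parameters. In
\S\S\ref{s:jets}--\ref{s:det} we assume $R$ admissible, and we fix an
algebraically closed field $K\supset k$ of infinite transcendence degree.
Varieties are then identified with their sets of $K$-points.

We write $\fm_S$ and $k(S)$ for the maximal ideal and residue field of a local
ring $S$. For a perfect $\mathbb F_p$-algebra $B$, we write $W(B)$ for the Witt
vectors and $[b]$ for the Teichm\"uller lift of $b\in B$. A complete local ring
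$S$ with perfect residue field of characteristic $p$ is a $W(k(S))$-algebra in a
unique way compatible with the residue map.

Ideals denoted by German letters are proper, and $v(\fa):=\min_{f\in\fa}v(f)$,
with $v(0)=\infty$.

\section{Definitions}\label{s:defs}

In this section the residue field of $R$ is arbitrary.

\subsection{Review of log discrepancies}

Let $S$ be a regular local ring that is birational and essentially of finite
type over $R$. The \emph{Jacobian ideal} $J_{S/R}$ is the zeroth Fitting ideal of
$\Omega_{S/R}$. It is principal, and it is multiplicative in towers \cite{LS}.

\begin{defn}
A \emph{divisor over $R$} is such a ring $E$ of dimension $1$. A
\emph{divisorial valuation} is a valuation $v=q\ord_E$ with $q\in\QQ_{>0}$. It is
\emph{integral} if $q\in\ZZ$, and its \emph{center} is $\fm_E\cap R$. Its
\emph{log discrepancy} is
\[
 A(v)=A_R(v):=q\,(1+\ord_E J_{E/R}).
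\]
\end{defn}

Thus $A_R(v)=A_S(v)+v(J_{S/R})$ when $R\subset S\subset E$.

\begin{rk}\label{rk:quadratic}
Let $y_1,\dotsc,y_d$ be a regular system of parameters of $S$, with $d\geq2$. A
\emph{quadratic transform} of $S$ is, after renumbering, a localization $S'$ of
$S[y_2/y_1,\dotsc,y_d/y_1]$ at a prime containing $y_1$. It is regular,
$J_{S'/S}=(y_1^{d-1})$, and $\dim S'+\trdeg_{k(S)}k(S')=d$.

If $E$ has center $\fm$, then the sequence of quadratic transforms
$R=S_0\subset S_1\subset\dotsb$ dominated by $E$ ends with $S_l=E$ for some $l$
\cite[Proposition 3]{Ab}. Hence for $v=q\ord_E$,
\[
 A(v)=q+\sum_{j<l}(\dim S_j-1)\,v(\fm_{S_j}).
\]
For example, $A(\ord_\fm)=n$.
\end{rk}

\begin{defn}
An \emph{$\RR$-ideal} is a formal product $\ba=\prod_{j=1}^r\fa_j^{c_j}$ with
$r\geq1$ and real exponents $c_j>0$. We put $v(\ba):=\sum_jc_jv(\fa_j)$ and
\[
 \lct(\ba):=\inf_v A(v)/v(\ba),
\]
where $v$ runs through the divisorial valuations. A divisor \emph{computes}
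$\lct(\ba)$ if it attains the infimum and the $\fa_j$ are nonzero. We say that
$\ba$ is \emph{log canonical} if $\lct(\ba)\geq1$. The \emph{$N$th truncation} of
$\ba$ is
\[
 \ba^{(N)}:=\prod\nolimits_j(\fa_j+\fm^N)^{c_j},\qquad N\geq1.
\]
\end{defn}

We shall use the standard fact that when a log resolution of $\prod_j\fa_j$
exists, one of the components of its normal crossings divisor computes
$\lct(\ba)$ \cite[\S2.1]{Ko3}. Log resolutions exist when $R\supset\QQ$
\cite{Te}.

\subsection{Moving the center to the closed point}

\begin{lem}\label{st:specialize}
For every divisorial valuation $v$ and every $\epsilon>0$, there is a divisorial
valuation $w$ centered at $\fm$ with $w\geq v$ on $R$ and
$A(w)\leq A(v)+\epsilon$.
\end{lem}

\begin{proof}
We may assume that $v=\ord_E$ and that its center $\fp$ is not $\fm$. Working
along a saturated chain of primes from $\fp$ to $\fm$, we reduce to
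$\dim R/\fp=1$.

We first find a two-dimensional regular local ring $S$, dominating $R$ and
birational and essentially of finite type over it, with regular parameters $y,z$
such that $E=S_{(z)}$. We use induction on the number of quadratic transforms
between $R_\fp$ and $E$. Since $R/\fp$ is excellent of dimension $1$, finitely
many quadratic transforms of $R$ make it regular, and they leave $R_\fp$
unchanged. So assume $R/\fp$ regular. If $R_\fp=E$, take $S=R$. Otherwise the
blowup $Y$ of $\fp$ is regular, and its local ring at the center $\eta$ of $E$ is
a quadratic transform of $R_\fp$. The closure of $\eta$ is proper and dominant
over $\Spec R/\fp$, so it has a point of codimension $1$ above $\fm$. Apply the
induction hypothesis to the local ring of $Y$ at that point.

Now $J_{S/R}=(z^{A(v)-1}h)$, where $h$ is congruent modulo $z$ to a unit times
$y^b$ for some $b\geq0$. For $m>b$, let $w_m$ be the monomial valuation on $S$
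with $w_m(y)=1$ and $w_m(z)=m$. Then $w_m\geq mv$ on $S$, and
\[
 A_R(w_m)=(m+1)+m\bigl(A(v)-1\bigr)+b=mA(v)+b+1.
\]
Take $w=w_m/m$ with $m$ large.
\end{proof}

\begin{cor}\label{st:closed_point}
In the definition of $\lct(\ba)$ it suffices to use valuations centered at
$\fm$. Moreover $\lct(\ba)=\inf_N\lct(\ba^{(N)})$.
\end{cor}

\begin{proof}
The first assertion follows from the lemma. For $v$ centered at $\fm$, the
numbers $v(\ba^{(N)})$ increase to $v(\ba)$, and this gives the second.
\end{proof}

\section{Jets and arcs}\label{s:jets}

From now until \S\ref{s:gaps}, the ring $R$ is admissible.

\subsection{Jets}

For a perfect $k$-algebra $B$, let $R_B$ be the $\fm$-adic completion of
$\widehat R\otimes_{W(k)}W(B)$. Then
\[
 R_B/\fm^NR_B=(R/\fm^N)\otimes_{W(k)}W(B),\qquad R_B/\fm R_B=B.
\]
Since $W(K)$ is flat over $W(k)$, the ring $R_K$ is regular local with regular
parameters $x_1,\dotsc,x_n$.

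We state the basic lemma in a form that allows a jet to be supported at several
points. Given $\varepsilon_1,\dotsc,\varepsilon_N\in B$, put
\[
 \ell_j:=t-[\varepsilon_j]\in W(B)[t],\qquad
 g_0:=1,\qquad g_j:=\ell_1\dotsm\ell_j.
\]

\begin{lem}\label{st:expansion}\hfill
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item Let $\sO$ be a $W(B)[t]$-algebra with $g_N\sO=0$ and $\sO/\ell_j\sO=B$ for
all $j$. Then every element of $\sO$ can be written as $\sum_{j<N}[b_j]g_j$ with
$b_j\in B$. For an element of $g_m\sO$ one may take $b_j=0$ for $j<m$.
\item Let each of $\xi_1,\dotsc,\xi_n\in W(B)[t]$ be divisible by every $\ell_j$.
Then \textup{(i)} applies to
\[
 \sO:=R_B[t]/(x_1-\xi_1,\dotsc,x_n-\xi_n,g_N).
\]
If $B=K$, then this ring has length $N$, and the $b_j$ are unique.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), note that $g_j\sO/g_{j+1}\sO$ is generated by $g_j$ over
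$\sO/\ell_{j+1}\sO=B$. In (ii) we have $\sO/\ell_j\sO=R_B/\fm R_B=B$.

Let $B=K$. Every maximal ideal of $\sO$ comes from one of the ideals
$(\fm,\ell_j)\subset R_K[t]$, at which $x_1-\xi_1,\dotsc,x_n-\xi_n,\ell_j$ is a
regular system of parameters. So the localization of $R_K[t]/(x_i-\xi_i)_i$ there
is a discrete valuation ring. In it, $\ell_{j'}$ is a uniformizer if
$\varepsilon_{j'}=\varepsilon_j$ and a unit otherwise. Hence $\sO$ has length
$N$, and each $g_j\sO/g_{j+1}\sO$ has length $1$. Uniqueness follows.
\end{proof}

\begin{rk}\label{rk:closed}
Suppose that, in (ii), $B$ is the perfection of the coordinate ring of an affine
$k$-variety $P$, and let $f\in R$. An expansion of $f$ over $B$ specializes, at
each point of $P(K)$, to the unique expansion over $K$. So the set of points at
which $f$ vanishes in the specialized ring is the zero locus of finitely many
elements of $B$. It is Zariski closed and defined over $k$.
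\end{rk}

\begin{defn}
For $M\geq1$, the \emph{space of $M$-jets} is the affine space
$J_M:=\bA^{n(M-1)}$ with coordinates $a_{ij}$, where $1\leq i\leq n$ and
$1\leq j<M$. To $a\in J_M$ we attach the ring
\[
 \sO_M(a):=R_K[t]\Big/\Bigl(x_1-\sum\nolimits_j[a_{1j}]t^j,\dotsc,
 x_n-\sum\nolimits_j[a_{nj}]t^j,\ t^M\Bigr).
\]
Given ideals $\fb_1,\dotsc,\fb_r$ and integers $0\leq\beta_j\leq M$, the
\emph{contact locus} is
\[
 \Cont_M(\fb_j\geq\beta_j):=
 \{\,a\in J_M\mid \fb_j\sO_M(a)\subset t^{\beta_j}\sO_M(a)\text{ for all }j\,\}.
\]
\end{defn}

The isomorphism class of the ring $\sO_M(a)$ depends on $a$ in general. For
$R=\ZZ_p$, the coordinates of $a$ are the digits of $p$ in terms of $t$.

\begin{lem}\label{st:cone}
A contact locus is closed and defined over $k$. It contains $0$, and so does
each of its irreducible components.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{rk:closed}, and $\fm\sO_M(0)=0$. The
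substitution $t\mapsto[\lambda]t$ shows that the locus is stable under
$a_{ij}\mapsto\lambda^ja_{ij}$ for $\lambda\in K^\times$. So each component is
stable too, and contains the limit as $\lambda\to0$.
\end{proof}

\subsection{Arcs}

In this subsection, $S$ is obtained from $R$ by finitely many quadratic
transforms. Let $y_1,\dotsc,y_d$ be regular parameters of $S$, and let
$z_1,\dotsc,z_s\in S$ lift a separating transcendence basis of $k(S)$ over $k$.
Then $d\geq1$ and $d+s=n$.

\begin{defn}
An \emph{arc} on $S$ is a local homomorphism $\gamma\colon S\to\sO$ that induces
a $k$-embedding on residue fields, where $\sO$ is a complete discrete valuation
ring with residue field $K$ and a chosen uniformizer $t$. Every element of $\sO$
is uniquely $\sum_{j\geq0}[b_j]t^j$, and we call $b_j$ its \emph{digit of index
$j$}.
\end{defn}

For a perfect subfield $L\subset K$, let $\sO(L,M)$ be the set of elements whose
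digits of index $<M$ lie in $L$. We write $W(L)[t]$ also for the image of this
ring in $\sO$.

\begin{lem}\label{st:subring}
Suppose that $p\in tW(L)[t]+t^M\sO$, as is the case if $p\in\sO(L,M)$. Then
$\sO(L,M)=W(L)[t]+t^M\sO$. This is a subring of $\sO$, and it contains the
inverse of each of its elements that is a unit in $\sO$.
\end{lem}

\begin{proof}
An element of $W(L)[t]$ has the form $[b]+pg+tg'$ with $b\in L$ and
$g,g'\in W(L)[t]$. By hypothesis it is congruent modulo $t^M$ to $[b]+tg''$ with
$g''\in W(L)[t]$. Repeating this gives the equality. A unit $[b](1-tg)$ is
inverted by the geometric series.
\end{proof}

\begin{lem}\label{st:generation}
Suppose that $L$ contains $k(S)$ and that all $\gamma(y_i)$ and $\gamma(z_i)$ lie
in $\sO(L,M)$. Then $\gamma(S)\subset\sO(L,M)$.
\end{lem}

\begin{proof}
We have $\gamma(S)\subset\sO(L,1)$. Suppose that $\gamma(S)\subset\sO(L,j)$ with
$1\leq j<M$. Since the $y_i$ generate $\fm_S$,
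\[
 \gamma(\fm_S)\subset tW(L)[t]+t^{j+1}\sO.
\]
As $p\in\fm_S$, \eqref{st:subring} shows that $\sO(L,j+1)$ is the ring
$W(L)[t]+t^{j+1}\sO$, and it contains $\gamma(\fm_S)$. It also contains
$\gamma(f)^p$ for every $f\in S$, because elements congruent modulo $t^j$ have
$p$th powers congruent modulo $t^{j+1}$. The residues of the $z_i$ form a
$p$-basis of $k(S)$, so $S$ is generated as a ring by $\fm_S$, the $z_i$, and the
$p$th powers. Hence $\gamma(S)\subset\sO(L,j+1)$.
\end{proof}

Let $L_M(S)\subset K$ be the perfect field generated by the digits of index $<M$
of all elements of $\gamma(S)$, and put
\[
 \delta_M(S):=nM-\trdeg_kL_M(S).
\]
By \eqref{st:generation}, $L_M(S)$ is algebraic over the field generated over $k$
by the digits of index $<M$ of the $n$ elements $\gamma(y_i)$, $\gamma(z_i)$. So
$\delta_M(S)$ is nonnegative and nondecreasing in $M$.

\begin{defn}
The \emph{codimension} of $\gamma$ on $S$ is
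$\delta(S):=\sup_M\delta_M(S)\in\ZZ_{\geq0}\cup\{\infty\}$.
\end{defn}

Put $\mu:=\ord_t\gamma(\fm_S)$. The digits of index $<\mu$ of the $\gamma(y_i)$
vanish, so
\[\tag{$*$}\label{disp:mu}
 \delta(S)\geq d\mu.
\]
If $d\geq2$ and $\mu<\infty$, number the $y_i$ so that $\ord_t\gamma(y_1)=\mu$.
Then $\gamma$ extends to $S[y_2/y_1,\dotsc,y_d/y_1]$, and hence to an arc on a
quadratic transform $S'$.

\begin{lem}\label{st:blowup}
In this situation, $\delta(S)=\delta(S')+(d-1)\mu$.
\end{lem}

\begin{proof}
Let $M>\mu$, and call a digit \emph{high} if its index lies in $[M-\mu,M)$.

Let $L$ be the perfect field generated by $L_{M-\mu}(S')$ and the high digits of
$\gamma(y_1),\gamma(z_1),\dotsc,\gamma(z_s)$. Then
\[
 \gamma(S')\subset W(L)[t]+t^{M-\mu}\sO,\qquad
 \gamma(y_1)\in t^\mu W(L)[t]+t^M\sO.
\]
Since $\fm_S\subset y_1S'$, we get $\gamma(\fm_S)\subset t^\mu W(L)[t]+t^M\sO$.
By \eqref{st:subring}, all $\gamma(y_i)$ lie in $\sO(L,M)$. So $L_M(S)\subset L$
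by \eqref{st:generation}. We adjoined $(s+1)\mu$ digits, and $n-s-1=d-1$. Hence
\[
 \delta_M(S)\geq\delta_{M-\mu}(S')+(d-1)\mu.
\]

Next let $L$ be the perfect field generated by $L_M(S)$ and the high digits of
$\gamma(y_i/y_1)$ for $2\leq i\leq d$. The elements $t^{-\mu}\gamma(y_i)$ lie in
$\sO(L,M-\mu)$, and the first of them is a unit. By \eqref{st:subring}, the
$\gamma(y_i/y_1)$ lie in $\sO(L,M-\mu)$, and therefore in $\sO(L,M)$. By
\eqref{st:subring} again, $\gamma(S')\subset\sO(L,M)$. Hence
\[
 \delta_M(S)\leq\delta_M(S')+(d-1)\mu.
\]
Now let $M\to\infty$.
\end{proof}

\begin{prop}\label{st:arcs}\hfill
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item If $\gamma$ is an arc on $R$ with $\delta(R)<\infty$, then
$v:=\ord_t\circ\gamma$ is an integral divisorial valuation centered at $\fm$, and
$A(v)\leq\delta(R)$.
\item Every integral divisorial valuation $v$ centered at $\fm$ arises in this
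way from an arc with $\delta(R)=A(v)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By \eqref{disp:mu}, $\mu$ is finite whenever $\delta$ is. So we may apply
\eqref{st:blowup} repeatedly as long as the dimension is at least $2$. Each step
lowers $\delta$, so we arrive at a ring $E$ of dimension $1$. Put
$q:=\ord_t\gamma(\fm_E)$. Then $q\leq\delta(E)<\infty$ and $v=q\ord_E$. The
inequality follows on comparing \eqref{st:blowup} with \eqref{rk:quadratic}.

(ii) Let $v=q\ord_E$. By the same comparison, it suffices to find an arc on $E$
with $\mu=\delta(E)=q$. Choose $y,z_1,\dotsc,z_{n-1}\in E$ as above. Let $C$ be
the unramified extension with residue field $k(E)$ of the completion of
$W(k)[Z_1,\dotsc,Z_{n-1}]_{(p)}$. Hensel's lemma gives a surjection
$C[[Y]]\to\widehat E$ with $Z_i\mapsto z_i$ and $Y\mapsto y$. Its kernel contains
an element $p-YG$. The quotient by this element is a discrete valuation ring, so
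$\widehat E=C[[Y]]/(p-YG)$.

Embed $k(E)$ in $K$ over $k$, and let $b_{i0}$ be the residue of $z_i$. Choose
elements $b_{ij}$ for $j\geq1$ and $b_j$ for $j\geq q$ of $K$ that are
algebraically independent over $k(E)$. By Hensel's lemma there is a local
homomorphism $\varphi\colon C[[Y]]\to W(K)[[t]]$ inducing the chosen embedding,
with
\[
 \varphi(Z_i)=\sum_{j\geq0}[b_{ij}]t^j,\qquad \varphi(Y)=\sum_{j\geq q}[b_j]t^j.
\]
The ring $\sO:=W(K)[[t]]/\bigl(p-\varphi(YG)\bigr)$ is a complete discrete
valuation ring with uniformizer $t$, and $\varphi$ induces an arc $E\to\sO$ with
$\mu=q$. For $M\geq q$, the field $L_M(E)$ has transcendence degree
$(n-1)M+(M-q)$. Hence $\delta(E)=q$.
\end{proof}

\subsection{Dimensions of contact loci}

\begin{thm}\label{st:contact}
We have
\[
 nM-\dim\Cont_M(\fb_j\geq\beta_j)=\min_v A(v),
\]
where $v$ runs through the integral divisorial valuations centered at $\fm$ with
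$v(\fb_j)\geq\beta_j$ for all $j$.
\end{thm}

\begin{proof}
Write $Z$ for the contact locus. Let $\gamma\colon R\to\sO$ be an arc, and let
$a\in J_M$ be given by the digits of the $\gamma(x_i)$. The natural surjection
$\sO_M(a)\to\sO/t^M$ is an isomorphism, since both rings have length $M$. So
$a\in Z$ if and only if $\ord_t\gamma(\fb_j)\geq\beta_j$ for all $j$. Also
$\delta_M(R)=nM-\trdeg_kk(a)$.

Given $v$ as in the statement, take $\gamma$ as in (\ref{st:arcs})(ii). Then
$a\in Z$. As $Z$ is defined over $k$, we get
$\dim Z\geq\trdeg_kk(a)\geq nM-A(v)$.

Conversely, choose $a\in Z$ with $\trdeg_kk(a)=\dim Z$. Choose $a_{ij}\in K$ for
$j\geq M$ algebraically independent over $k(a)$. The arc
\[
 R\to R_K[[t]]\Big/\Bigl(x_i-\sum\nolimits_{j\geq1}[a_{ij}]t^j\Bigr)_{1\leq i\leq n}
\]
has $\delta(R)=\delta_M(R)=nM-\dim Z$. Apply (\ref{st:arcs})(i).
\end{proof}

We record two consequences. Over $\mathbb C$ the first is due to Demailly and
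Koll\'ar \cite{DK}, and the proof by jets to Musta\c t\u a \cite{Mu}.

\begin{cor}\label{st:subadd}
We have $\lct(\fa+\fb)\leq\lct(\fa)+\lct(\fb)$. In particular,
\[
 0\leq\lct(\fa+\fm^N)-\lct(\fa)\leq n/N.
\]
\end{cor}

\begin{proof}
We may assume $\fa$ and $\fb$ nonzero. Let $v$ and $w$ be centered at $\fm$.
After scaling, they are integral with $v(\fa)=w(\fb)=M$. The loci
$\Cont_M(\fa\geq M)$ and $\Cont_M(\fb\geq M)$ have components of codimension at
most $A(v)-n$ and $A(w)-n$ in the affine space $J_M$. These meet at $0$ by
\eqref{st:cone}. So the intersection has codimension at most $A(v)+A(w)-2n$, and
the theorem gives $u$ with $u(\fa+\fb)\geq M$ and $A(u)\leq A(v)+A(w)$. Now use
\eqref{st:closed_point}. Finally, $\ord_\fm$ shows that $\lct(\fm^N)\leq n/N$.
\end{proof}

\begin{defn}
Let $\ba=\prod_j\fa_j^{c_j}$ and $\ba'=\prod_j\fa_j'^{\,c_j}$ be $\RR$-ideals with
the same exponents on admissible rings $R$ and $R'$, and let $N\geq2$. We say
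that they are \emph{$N$-close} if some ring isomorphism
$R/\fm^N\cong R'/\fm'^N$ carries the image of $\fa_j$ to the image of $\fa_j'$
for every $j$.
\end{defn}

\begin{cor}\label{st:close}
If $\ba$ and $\ba'$ are $N$-close, then $\lct(\ba^{(N)})=\lct(\ba'^{(N)})$.
\end{cor}

\begin{proof}
Since $N\geq2$, the rings have the same dimension. Identify their residue
fields, and choose corresponding parameters. Let $v$ be integral and centered at
$\fm$. Put $e:=v(\fm)$, $M:=Ne$, and $\beta_j:=v(\fa_j+\fm^N)\leq M$.

The locus $\Cont_M(\fm\geq e)$ is defined by $a_{ij}=0$ for $j<e$. For $a$ in it,
$\fm^N$ maps to $0$ in $\sO_M(a)$, so $\sO_M(a)$ depends only on $R/\fm^N$. Hence
the locus $\Cont_M(\fm\geq e,\ \fa_j+\fm^N\geq\beta_j)$ is the same for $R$ and
for $R'$. By \eqref{st:contact}, there is $v'$ over $R'$ with $A(v')\leq A(v)$
and $v'(\ba'^{(N)})\geq v(\ba^{(N)})$. Conclude by \eqref{st:closed_point} and
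symmetry.
\end{proof}

\section{Adding valuations}\label{s:add}

\subsection{Jets at two points}\label{ss:two_points}

Fix $M\geq1$. Let $P$ be the affine space with coordinates $\varepsilon$ and
$b_{ij}$, where $1\leq i\leq n$ and $2\leq j<2M$. Take $\ell_j:=t$ for odd $j$
and $\ell_j:=t-[\varepsilon]$ for even $j$, so that
$g_{2j}=t^j(t-[\varepsilon])^j$. For $(\varepsilon,b)\in P$ put
\[
 \sO(\varepsilon,b):=R_K[t]/(x_1-\xi_1,\dotsc,x_n-\xi_n,g_{2M}),\qquad
 \xi_i:=\sum_{2\leq j<2M}[b_{ij}]g_j.
\]
This ring has length $2M$ by \eqref{st:expansion}. We identify the hyperplane
$\varepsilon=0$ with the subspace of $J_{2M}$ on which the coordinates $a_{i1}$
vanish. Then $\sO(0,b)=\sO_{2M}(b)$. Away from this hyperplane we find pairs of
$M$-jets.

\begin{lem}\label{st:two_points}
There is an injective map
\[
 \psi\colon K^\times\times J_M\times J_M\to P,\qquad
 (\varepsilon,a',a'')\mapsto(\varepsilon,b),
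\]
whose coordinates are $p$-power roots of regular functions, such that
$\psi(\varepsilon,0,0)=(\varepsilon,0)$ and
\[
 \sO(\varepsilon,b)\cong\sO_M(a')\times\sO_M(a'')
\]
as $R_K$-algebras, with $t\mapsto(t,t+[\varepsilon])$.
\end{lem}

\begin{proof}
Let $B$ be the perfection of $k[\varepsilon^{\pm1},a'_{ij},a''_{ij}]$. Form the
rings $\sO_M(a')$ and $\sO_M(a'')$ with $R_B$ in place of $R_K$, and make their
product $\sO$ an $R_B[t]$-algebra by $t\mapsto(t,t+[\varepsilon])$. The two
factors are killed by $t^M$ and $(t-[\varepsilon])^M$, respectively, and these
elements generate the unit ideal. So $\sO$ is a quotient of $R_B[t]$, it is
killed by $g_{2M}$, and
\[
 \sO/t\sO=\sO/(t-[\varepsilon])\sO=B,\qquad x_i\in g_2\sO.
\]
By (\ref{st:expansion})(i) we can write $x_i=\sum_{2\leq j<2M}[b_{ij}]g_j$ in
$\sO$, with $b_{ij}\in B$. This defines $\psi$.

At a $K$-point we obtain a surjection
$\sO(\varepsilon,b)\to\sO_M(a')\times\sO_M(a'')$ between rings of length $2M$,
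hence an isomorphism. We recover $a'$ from $(\varepsilon,b)$ by expanding the
$x_i$ in powers of $t$ in $\sO(\varepsilon,b)/t^M$. We recover $a''$ in the same
way using $t-[\varepsilon]$. So $\psi$ is injective. If $a'=a''=0$, then $x_i=0$
in $\sO(\varepsilon,b)$, and $b=0$ by uniqueness of expansions.
\end{proof}

\subsection{The addition theorem}

\begin{thm}\label{st:add}
Let $v$ and $w$ be divisorial valuations centered at $\fm$, and let
$\fb_1,\dotsc,\fb_r$ be nonzero ideals. Then there is a divisorial valuation $u$
centered at $\fm$ such that $A(u)\leq A(v)+A(w)$ and
$u(\fb_j)\geq v(\fb_j)+w(\fb_j)$ for all $j$.
\end{thm}

\begin{proof}
Multiplying $v$ and $w$ by a common integer, we may assume that both are
integral. Put $\alpha_j:=v(\fb_j)$ and $\beta_j:=w(\fb_j)$, and let $M$ be at
least as large as all of these. By \eqref{st:contact}, there are irreducible
components
\[
 Z'\subset\Cont_M(\fb_j\geq\alpha_j),\qquad Z''\subset\Cont_M(\fb_j\geq\beta_j)
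\]
with $\dim Z'\geq nM-A(v)$ and $\dim Z''\geq nM-A(w)$.

Let $Y\subset P$ be the closure of $\psi(K^\times\times Z'\times Z'')$. The map
$\psi$ is injective, and it becomes a morphism after composition with a power of
Frobenius. So $Y$ is irreducible of dimension $1+\dim Z'+\dim Z''$. Both $Z'$ and
$Z''$ contain $0$ by \eqref{st:cone}. Hence $Y$ contains $(\varepsilon,0)$ for all
$\varepsilon\neq0$, and therefore contains $(0,0)$. Thus
$Y_0:=Y\cap\{\varepsilon=0\}$ is nonempty, and by Krull's principal ideal theorem
\[
 \dim Y_0\geq 2nM-A(v)-A(w).
\]

At every point of $\psi(K^\times\times Z'\times Z'')$, the product decomposition
in \eqref{st:two_points} gives
\[
 \fb_j\,\sO(\varepsilon,b)\subset
 t^{\alpha_j}(t-[\varepsilon])^{\beta_j}\,\sO(\varepsilon,b).
\]
This inclusion is a closed condition on all of $P$. Indeed,
$t^{\alpha_j}(t-[\varepsilon])^{\beta_j}$ divides $g_{2M}$, and \eqref{rk:closed}
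applies to its $\alpha_j+\beta_j$ linear factors, each of which divides the
$\xi_i$. So the inclusion holds on $Y_0$. That is,
\[
 Y_0\subset\Cont_{2M}(\fb_j\geq\alpha_j+\beta_j).
\]
Now apply \eqref{st:contact} with $2M$ in place of $M$.
\end{proof}

\begin{eg}
Let $R=\ZZ_p[[x]]$. Let $v$ and $w$ be monomial with weights $(1,m)$ in the
parameters $(p,x)$ and $(p,x-p)$, respectively. For the ideals $(x)$ and
$(x-p)$, the conditions on $u$ force $u(\fm)\geq m+1$. They are met by
$u=(m+1)\ord_\fm$, for which $A(u)=2m+2=A(v)+A(w)$.
\end{eg}

\section{Finite determinacy}\label{s:det}

\subsection{Semicontinuity}

Both theorems of this section come from the following criterion for discarding
terms of high order.

\begin{prop}\label{st:discard}
Let $\ba=\prod_j\fa_j^{c_j}$, let $\fq_1,\dotsc,\fq_r$ be nonzero ideals, and
suppose that $\ba^+:=\prod_j(\fa_j+\fq_j)^{c_j}$ is log canonical. Suppose that
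there are $\theta>0$ and divisorial valuations $w_1,w_2,\dotsc$ centered at $\fm$
such that
\[
 A(w_m)=1,\qquad \lim_m w_m(\ba^+)=1,\qquad
 w_m(\fq_j)\geq w_m(\fa_j+\fq_j)+\theta\quad\text{for all $m$, $j$.}
\]
Then $\ba$ is log canonical.
\end{prop}

\begin{proof}
The last condition gives $w_m(\fa_j)=w_m(\fa_j+\fq_j)$. In particular
$\fa_j\neq0$. By \eqref{st:closed_point}, it suffices to show that
$A(v)\geq v(\ba)$ for $v$ centered at $\fm$. Scale $v$ so that
$v(\fa_j)\leq\theta$ for all $j$. By \eqref{st:add} there is $u_m$ with
$A(u_m)\leq A(v)+1$ and
\[
 u_m(\fa_j)\geq v(\fa_j)+w_m(\fa_j),\qquad
 u_m(\fq_j)\geq w_m(\fq_j)\geq v(\fa_j)+w_m(\fa_j).
\]
Since $\ba^+$ is log canonical,
\[
 A(v)+1\geq A(u_m)\geq u_m(\ba^+)\geq v(\ba)+w_m(\ba^+).
\]
Let $m\to\infty$.
\end{proof}

\begin{thm}\label{st:semicont}
Let $E$ be a divisor over $R$, with any center, that computes $\lct(\fa)$. Put
$\fq:=\{f\in R\mid\ord_Ef>\ord_E\fa\}$. If $\fb+\fq=\fa+\fq$, then
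$\lct(\fb)=\lct(\fa)$.
\end{thm}

\begin{proof}
Put $c:=\lct(\fa)$. Since $\ord_E\fb=\ord_E\fa$, we have $\lct(\fb)\leq c$.

For the other inequality we apply \eqref{st:discard} to $\fb^c$ and $\fq$. The
$\RR$-ideal $(\fb+\fq)^c$ is log canonical, because $\fb+\fq\supset\fa$. Let
$v:=\ord_E/A(\ord_E)$. Then $v(\fb+\fq)=1/c$ and $v(\fq)=1/c+2\theta$ for some
$\theta>0$. By \eqref{st:specialize} there are $v_m\geq v$ centered at $\fm$ with
$A(v_m)\leq1+1/m$. They satisfy
\[
 1\leq c\,v_m(\fb+\fq)\leq A(v_m)\leq1+1/m,\qquad v_m(\fq)\geq1/c+2\theta.
\]
So the valuations $w_m:=v_m/A(v_m)$, for $m$ large, satisfy the hypotheses of
\eqref{st:discard}. Hence $\fb^c$ is log canonical.
\end{proof}

\subsection{Truncations}

The numbers $\lct(\ba^{(N)})$ form a nonincreasing sequence with limit
$\lct(\ba)$. We now show that the first repetition in this sequence already
gives the limit.

\begin{thm}\label{st:pause}
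If $\lct(\ba^{(N)})=\lct(\ba^{(N+1)})$, then $\lct(\ba)=\lct(\ba^{(N)})$.
\end{thm}

\begin{proof}
If the common value is $0$ there is nothing to prove. Otherwise scale the
exponents so that it is $1$. We must show that $\ba$ is log canonical, and we
apply \eqref{st:discard} with all $\fq_j=\fm^{N+1}$.

Choose $w_m$ centered at $\fm$ with $A(w_m)=1$ and $w_m(\ba^{(N)})\to1$. We have
\[
 w_m(\ba^{(N)})\leq w_m(\ba^{(N+1)})\leq1.
\]
So $w_m(\ba^{(N+1)})\to1$, and for each $j$ the nonnegative numbers
\[
 \eta_{mj}:=w_m(\fa_j+\fm^{N+1})-w_m(\fa_j+\fm^N)
\]
tend to $0$. Also $w_m(\ba^{(N)})\leq Nw_m(\fm)\sum_jc_j$, so there is $\theta>0$
with $w_m(\fm)\geq2\theta$ for large $m$. For large $m$ we conclude that
\begin{align*}
 w_m(\fm^{N+1})&\geq w_m(\fa_j+\fm^N)+w_m(\fm)\\
 &=w_m(\fa_j+\fm^{N+1})-\eta_{mj}+w_m(\fm)
 \geq w_m(\fa_j+\fm^{N+1})+\theta.\qedhere
\end{align*}
\end{proof}

\begin{cor}\label{st:determinacy}
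Suppose that $\lct(\ba)=\lct(\ba^{(N)})$. Then $\lct(\ba')=\lct(\ba)$ for every
$\ba'$, on any admissible ring, that is $(N+1)$-close to $\ba$.
\end{cor}

\begin{proof}
We have $\lct(\ba^{(N)})=\lct(\ba^{(N+1)})=\lct(\ba)$. Apply \eqref{st:close} at
level $N+1$, once to $\ba,\ba'$ and once to $\ba^{(N)},\ba'^{(N)}$. This shows
that $\lct(\ba'^{(N+1)})$ and $\lct(\ba'^{(N)})$ both equal $\lct(\ba)$. Now use
\eqref{st:pause}.
\end{proof}

\begin{rk}\label{rk:computed}
The equality $\lct(\ba)=\lct(\ba^{(N)})$ holds, in any characteristic, if a
divisor $E$ centered at $\fm$ computes $\lct(\ba)$ and
$N\ord_E\fm\geq\ord_E\fa_j$ for all $j$. The level $N+1$ in the corollary is the
best possible. In a discrete valuation ring, the ideals $\fm^N$ and $\fm^{N+1}$
are $N$-close and have different thresholds.
\end{rk}

\begin{eg}
The rings $k[[x_1,\dotsc,x_n]]$ and $W(k)[p^{1/e}][[x_2,\dotsc,x_n]]$ have
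isomorphic quotients by the $e$th powers of their maximal ideals, with $x_1$
corresponding to $p^{1/e}$. Suppose that $f\in k[[x_1,\dotsc,x_n]]$ has its
threshold computed by a divisor centered at the origin. Lift its coefficients to
$W(k)$ in any way, and replace $x_1$ by $p^{1/e}$. For all large $e$, the result
has exactly the same threshold as $f$.
\end{eg}

\section{Gaps between thresholds}\label{s:gaps}

We now let the residue characteristic tend to infinity. The passage to a limit
follows \cite{dFM,Ko2,dFEM}, with the ring varying as in Schoutens's
cataproducts \cite{Sc}.

\subsection{The limit of a sequence of rings}\label{ss:limit}

For $i\geq1$, let $(R_i,\fm_i)$ be an admissible ring of dimension $n$ and residue
characteristic $p_i$, with chosen regular parameters and with ideals
$\fa_{i1},\dotsc,\fa_{ir}$. Assume that $p_i\to\infty$. Fix a nonprincipal
ultrafilter on the indices, to which the words ``almost all'' will refer.

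Let $Q_N$ be the ultraproduct of the rings $R_i/\fm_i^N$. It is local, and its
residue field $F$ has characteristic $0$. Its associated graded ring is
$F[X_1,\dotsc,X_n]/(X)^N$, where the $X_l$ are the classes of the chosen
parameters. So $R_\infty:=\varprojlim Q_N$ is a complete regular local ring with
$R_\infty/\fm_\infty^N=Q_N$. Choose a coefficient field, so that
$R_\infty=F[[X_1,\dotsc,X_n]]$.

For each $j$, the ultraproducts of the ideals $(\fa_{ij}+\fm_i^N)/\fm_i^N$ form
an inverse system with surjective transition maps. Let
$\fa_{\infty j}\subset R_\infty$ be its limit. For $c=(c_j)\in\RR_{>0}^r$ and
$i\leq\infty$, write $\ba_i(c):=\prod_j\fa_{ij}^{c_j}$.

\begin{lem}\label{st:compare}
Fix $N\geq2$. The number $\lct\bigl(\ba_\infty(c)^{(N)}\bigr)$ depends
continuously on $c$. For almost all $i$,
\[
 \lct\bigl(\ba_i(c)^{(N)}\bigr)=\lct\bigl(\ba_\infty(c)^{(N)}\bigr)
 \qquad\text{for all $c$.}
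\]
\end{lem}

\begin{proof}
The ideal $\fa_{\infty j}+\fm_\infty^N$ is extended from an ideal
$\fb_j\supset(X)^N$ of $F[X]$. Choose a projective log resolution of
$(X)\prod_j\fb_j$ that is an isomorphism away from the origin. These data spread
out over a finitely generated subring $T\subset F$, which we may take to be
smooth over $\ZZ$. We obtain ideals $\fb_j\supset(X)^N$ of $T[X]$ and a
projective morphism $\pi\colon Y\to\bA^n_T$ such that
\begin{itemize}
\item $Y$ is smooth over $T$, and $\pi$ is an isomorphism away from the zero
section;
\item the preimage of the zero section has as its support a relative simple
normal crossings divisor $\sum_lE_l$, with each $E_l\to\Spec T$ surjective;
\item $\fb_j$ pulls back to the ideal of $\sum_l\nu_{lj}E_l$, and the Jacobian
ideal of $\pi$ is the ideal of $\sum_l(A_l-1)E_l$.
\end{itemize}

Let $S$ be any excellent regular local $T$-algebra with regular parameters
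$x_1,\dotsc,x_n$, and map $T[X]$ to $S$ by $X\mapsto x$. We claim that
\[\tag{$*$}\label{disp:formula}
 \lct\Bigl(\prod\nolimits_j(\fb_jS)^{c_j}\Bigr)
 =\min_l\frac{A_l}{\sum_jc_j\nu_{lj}}.
\]
Let $Y_S:=Y\times_{\bA^n_T}\Spec S$. It is cut out in $Y\times_T\Spec S$ by the
$n$ equations $\pi^*X_m=x_m$. Let $y$ be a closed point of $Y_S$. It lies above
$\fm_S$, and hence on some $E_l$. Choose functions $z_1,\dotsc,z_n$ near $y$ that
restrict to regular parameters of the smooth fiber $Y\otimes_Tk(S)$ and include
equations for the $E_l$ through $y$. Then $(x,z)$ is a regular system of
parameters of $Y\times_T\Spec S$ at $y$, and $\pi^*X_m\in(z)$. Hence $Y_S$ is
regular at $y$, with regular parameters $z$.

So $Y_S$ is regular, and the $E_l$ cut out on it a simple normal crossings
divisor whose support is the closed fiber. Each $E_l$ meets $Y_S$. Away from the
closed fiber, $Y_S\to\Spec S$ is an isomorphism. Thus $Y_S$ is a log resolution.
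Fitting ideals of differentials commute with base change, so
\eqref{disp:formula} follows.

Taking $S=R_\infty$ proves continuity. By \eqref{st:close} we may replace each
$R_i$ by its completion. Since $T$ is finitely presented, the map
$T\to F\to Q_N$ is represented by homomorphisms $T\to R_i/\fm_i^N$ for almost all
$i$. These lift to $R_i$ because $T$ is smooth over $\ZZ$. By {\L}o\'s's theorem,
$\fb_jR_i=\fa_{ij}+\fm_i^N$ for almost all $i$. Now take $S=R_i$ in
\eqref{disp:formula}.
\end{proof}

\begin{thm}\label{st:limit_lc}
Let $c^{1},c^{2},\dotsc\in\RR_{>0}^r$ converge to $c\in\RR_{>0}^r$, and suppose
that $\ba_i(c^{i})$ is log canonical for every $i$. Then $\ba_i(c)$ is log
canonical for all but finitely many $i$.
\end{thm}

\begin{proof}
Since we may pass to subsequences, it suffices to prove the conclusion for almost
all $i$. By \eqref{st:compare}, $\ba_\infty(c)^{(N)}$ is log canonical for every
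$N\geq2$. So $\ba_\infty(c)$ is log canonical by \eqref{st:closed_point}. In
particular the $\fa_{\infty j}$ are nonzero.

Take a log resolution of $\fm_\infty\prod_j\fa_{\infty j}$. On it we see that
there is a largest $\lambda\geq0$ for which $\ba_\infty(c)\,\fm_\infty^\lambda$ is
log canonical, and that this $\RR$-ideal has threshold $1$, computed by a divisor
centered at $\fm_\infty$. (The last factor is omitted if $\lambda=0$.) By
\eqref{rk:computed}, its $N$th and $(N+1)$st truncations both have threshold $1$
for some $N\geq2$.

Apply \eqref{st:compare} at these two levels, with $\fm_i$ added to the list of
ideals if $\lambda>0$. For almost all $i$, the $N$th and $(N+1)$st truncations of
$\ba_i(c)\,\fm_i^\lambda$ both have threshold $1$. By \eqref{st:pause}, this
$\RR$-ideal is log canonical. Hence so is $\ba_i(c)$.
\end{proof}

\subsection{The gap theorem}

\begin{thm}\label{st:dcc}
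Let $n\geq1$, and let $I\subset\RR_{>0}$ satisfy the descending chain condition.
There are $\epsilon>0$ and $p_0$ with the following property. If $\ba$ is an
$\RR$-ideal with exponents in $I$ on an admissible ring of dimension $n$ and
residue characteristic $p>p_0$, and if $\lct(\ba)>1-\epsilon$, then $\ba$ is log
canonical.
\end{thm}

\begin{proof}
Otherwise there are $\RR$-ideals $\ba_i=\prod_j\fa_{ij}^{c_{ij}}$ with
$p_i\to\infty$ whose thresholds $\lambda_i$ lie in $(1/2,1)$ and tend to $1$.
Evaluating on $\ord_{\fm_i}$ gives $\sum_jc_{ij}\leq2n$. Since $I$ has a least
element, both the exponents and the number of factors are bounded. After passing
to a subsequence, the number of factors is constant, and for each $j$ the
sequence $c_{ij}$ is nondecreasing, with limit $c_j$.

Apply \eqref{st:limit_lc} to the exponents $\lambda_ic_{ij}$. It shows that
$\prod_j\fa_{ij}^{c_j}$ is log canonical for large $i$. As $c_{ij}\leq c_j$, so is
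$\ba_i$. This contradicts $\lambda_i<1$.
\end{proof}

\begin{cor}\label{st:gap}
For every $n\geq1$ and $c>0$ there are $\epsilon>0$, $p_0$, and $N$ such that the
following hold for ideals in admissible rings of dimension $n$ and residue
characteristic $p>p_0$.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item No log canonical threshold lies in $(c-\epsilon,c)$.
\item If $\fa$ and $\fa'$ are $N$-close, then $\lct(\fa)\geq c$ if and only if
$\lct(\fa')\geq c$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), take $I=\{c\}$. For (ii), take $N\geq2$ with $n/N<\epsilon$. By (i) and
\eqref{st:subadd}, we have $\lct(\fa)\geq c$ if and only if
$\lct(\fa+\fm^N)\geq c$. Now use \eqref{st:close}.
\end{proof}

Finally we obtain the analog of the results on accumulation points in
\cite{dFM,Ko2}.

\begin{cor}\label{st:limits}
Let $\fa_i$ be ideals in admissible rings of dimension $n$ whose residue
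characteristics tend to infinity, and suppose that $\lct(\fa_i)\to c>0$.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item We have $\lct(\fa_i)\geq c$ for all but finitely many $i$.
\item The number $c$ is the threshold of an ideal in an excellent regular local
$\QQ$-algebra of dimension $n$. In particular, $c$ is rational.
\item If $\lct(\fa_i)\neq c$ for all $i$, then $c$ is the threshold of an ideal in
an excellent regular local $\QQ$-algebra of dimension less than $n$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from \eqref{st:gap}. Form the limit ideal $\fa_\infty$ as in
\S\ref{ss:limit}. By \eqref{st:compare} and \eqref{st:subadd},
$\lct(\fa_\infty+\fm_\infty^N)\in[c,c+n/N]$ for all $N\geq2$. So
$\lct(\fa_\infty)=c$ by \eqref{st:closed_point}. A divisor $E$ on a log resolution
computes this threshold, which proves (ii).

Suppose that $E$ is centered at $\fm_\infty$. Then \eqref{rk:computed},
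\eqref{st:compare}, and \eqref{st:pause} give $\lct(\fa_i)=c$ for almost all $i$.
So under the hypothesis of (iii), the center $\fp$ of $E$ is not maximal, and $c$
is the threshold of $\fa_\infty$ in $(R_\infty)_\fp$.
\end{proof}

\begin{rk}\label{rk:fixed_p}
Thresholds in dimension $n$ are at most $n$. So by (\ref{st:limits})(i), a
strictly increasing sequence of them involves only finitely many residue
characteristics. This reduces the ascending chain condition for admissible rings
to one prime at a time.

For a fixed prime, the limit ring $R_\infty$ no longer contains $\QQ$. We used
resolution of singularities for $R_\infty$ in \eqref{st:compare}, and again to
find a divisor computing the threshold in \eqref{st:limit_lc}. We have no
replacement for these two steps, and for this reason our gap theorem excludes
finitely many primes. The results of \S\S\ref{s:jets}--\ref{s:det} exclude none.
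\end{rk}

\begin{thebibliography}{dFEM}

\bibitem[Ab]{Ab}
S.~Abhyankar, \emph{On the valuations centered in a local domain},
Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem[BD]{BD}
A.~Beilinson and V.~Drinfeld, \emph{Chiral algebras},
Amer. Math. Soc. Colloq. Publ., vol.~51, 2004.

\bibitem[BMP+]{BMP}
B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and
J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program
for threefolds in mixed characteristic},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{138} (2023), 69--227.

\bibitem[Bo]{Bo}
J.~Borger, \emph{Conductors and the moduli of residual perfection},
Math. Ann. \textbf{329} (2004), 1--30.

\bibitem[CFM+]{CFM}
H.~Cai, A.~Fayolle, L.~Ma, K.~Schwede, I.~Smirnov, K.~Tucker, and J.~Waldron,
\emph{Perfectoid pure and signature pairs}, arXiv:2610.22059.

\bibitem[dFEM]{dFEM}
T.~de Fernex, L.~Ein, and M.~Musta\c t\u a, \emph{Shokurov's ACC conjecture for
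log canonical thresholds on smooth varieties},
Duke Math. J. \textbf{152} (2010), 93--114.

\bibitem[dFM]{dFM}
T.~de Fernex and M.~Musta\c t\u a, \emph{Limits of log canonical thresholds},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 491--515.

\bibitem[De]{De}
P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps
locaux de caract\'eristique $0$}, Repr\'esentations des groupes r\'eductifs sur un
corps local, Hermann, Paris, 1984, pp.~119--157.

\bibitem[DK]{DK}
J.-P.~Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity
exponents and K\"ahler--Einstein metrics on Fano orbifolds},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 525--556.

\bibitem[ELM]{ELM}
L.~Ein, R.~Lazarsfeld, and M.~Musta\c t\u a, \emph{Contact loci in arc spaces},
Compos. Math. \textbf{140} (2004), 1229--1244.

\bibitem[Gr]{Gr}
M.~J.~Greenberg, \emph{Schemata over local rings},
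Ann. of Math. (2) \textbf{73} (1961), 624--648.

\bibitem[HMX]{HMX}
C.~D.~Hacon, J.~McKernan, and C.~Xu, \emph{ACC for log canonical thresholds},
Ann. of Math. (2) \textbf{180} (2014), 523--571.

\bibitem[KV]{KV}
M.~Kapranov and E.~Vasserot, \emph{Vertex algebras and the formal loop space},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{100} (2004), 209--269.

\bibitem[Ko1]{Ko1}
J.~Koll\'ar, \emph{Singularities of pairs}, Algebraic geometry, Santa Cruz 1995,
Proc. Sympos. Pure Math., vol.~62, Part 1, Amer. Math. Soc., 1997, pp.~221--287.

\bibitem[Ko2]{Ko2}
J.~Koll\'ar, \emph{Which powers of holomorphic functions are integrable?},
arXiv:0805.0756.

\bibitem[Ko3]{Ko3}
J.~Koll\'ar, \emph{Singularities of the minimal model program},
Cambridge Tracts in Math., vol.~200, Cambridge Univ. Press, 2013.

\bibitem[LS]{LS}
J.~Lipman and A.~Sathaye, \emph{Jacobian ideals and a theorem of
Brian\c con--Skoda}, Michigan Math. J. \textbf{28} (1981), 199--222.

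\bibitem[Mu]{Mu}
M.~Musta\c t\u a, \emph{Singularities of pairs via jet schemes},
J. Amer. Math. Soc. \textbf{15} (2002), 599--615.

\bibitem[Sa]{Sa}
K.~Sato, \emph{Ascending chain condition for $F$-pure thresholds on a fixed
strongly $F$-regular germ}, Compos. Math. \textbf{155} (2019), 1194--1223.

\bibitem[Sc]{Sc}
H.~Schoutens, \emph{The use of ultraproducts in commutative algebra},
Lecture Notes in Math., vol.~1999, Springer, 2010.

\bibitem[Te]{Te}
M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic
zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem[XZ]{XZ}
C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume
function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\bibitem[Zh]{Zh}
Z.~Zhu, \emph{Log canonical thresholds in positive characteristic},
Math. Z. \textbf{287} (2017), 1235--1253.

\end{thebibliography}
\end{document}
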